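\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\g}{\bar g}
\newcommand{\pd}{\partial}
\newcommand{\TT}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Time dependent coefficients in the accessible region]{Uniqueness and non-uniqueness for time dependent coefficients of hyperbolic equations in the accessible region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the determination of time dependent magnetic and electric potentials in a wave equation from the Dirichlet to Neumann map on the lateral boundary of a Lorentzian cylinder. Suppose that two smooth sets of coefficients agree on a time slab that no light ray crosses. We prove that if their Dirichlet to Neumann maps coincide, then they are gauge equivalent in the whole region that is causally accessible from the boundary. No ray transform is inverted, and there is no condition on curvature, conjugate points or convexity. Trapped rays are allowed if the operator is static in the slab. We also show that the corresponding statement without prior knowledge is false. For the Euclidean unit disc and every observation time $T<2$, there is a smooth complex potential that is not identically zero in the accessible region and has the Dirichlet to Neumann map of the free equation.
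\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Let $M$ be a smooth compact connected manifold of dimension $n\ge2$ with non-empty boundary. We set
\[
\M=[0,T]\times M,\qquad \Sigma=(0,T)\times\pd M,\qquad \g=-dt^2+g(t),
\]
where $g(t)$ is a smooth family of Riemannian metrics on $M$. When $g$ does not depend on $t$ we speak of the product case. The gradient, Laplace--Beltrami operator and scalar product of $\g$ are written $\nabla$, $\Delta$ and $\langle\cdot,\cdot\rangle$. For a smooth complex one-form $\A$ and a smooth complex function $q$ on $\M$, put
\[
L_{\A,q}=-\Delta+\A\nabla+q .
\]
Given $h\in C_c^\infty(\Sigma)$, let $u$ solve $L_{\A,q}u=0$ with $u|_\Sigma=h$ and zero Cauchy data at $t=0$. With $\bar\nu$ the outward unit normal, the Dirichlet to Neumann (DN) map is
\[
\Lambda_{\A,q}h=\big(\pd_{\bar\nu}u-\tfrac12\A(\bar\nu)u\big)\big|_\Sigma .
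\]
The metric is known, and the task is to find $\A$ and $q$ from this map. A conformal factor in $\g$ would add no generality, since it can be moved into the lower order terms.

\subsection{Natural obstructions}
Write $L_j=L_{\A_j,q_j}$. If $\psi$ vanishes on $\Sigma$ and $L_1=e^{\psi}L_2e^{-\psi}$, that is, if
\begin{equation}\label{gauge}
\A_1=\A_2+2d\psi,\qquad q_1=q_2+\Delta\psi-\A_2\nabla\psi-\langle\nabla\psi,\nabla\psi\rangle,
\end{equation}
then the two DN maps are equal.

Causality imposes a second restriction. Let $\D$ be the set of interior points of timelike curves in $\M$ that begin and end on $\Sigma$. In the product case
\[
\D=\{(t,x): \dist(x,\pd M)<t<T-\dist(x,\pd M)\}.
\]
The coefficients outside $\overline\D$ have no effect on the DN map. We call $\D$ the accessible region. The strongest conceivable uniqueness statement is therefore the following.
\begin{equation}\label{conj}
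\text{The DN map always determines $\A$ and $q$ on $\D$, up to \eqref{gauge}.}
\end{equation}

\subsection{Main results}
We prove \eqref{conj} for coefficients that are known in one slab
\[
\mathcal S=[T_1,T_2]\times M,\qquad 0\le T_1<T_2\le T,
\]
and we disprove it in general. The slab can be placed anywhere in $\M$.

\begin{hypothesis}\label{hyp}
At least one of the following holds.
\begin{itemize}
\item[(i)] No null geodesic contained in $\M$ (it may touch $\Sigma$) runs from $t=T_1$ to $t=T_2$.
\item[(ii)] The metric $g$ and the coefficients $\A_2,q_2$ are independent of $t$ in $\mathcal S$, and there $T_2-T_1>2\max_x\dist(x,\pd M)$.
\end{itemize}
\end{hypothesis}

\begin{thm}\label{t1}
Let $\A_1,\A_2,q_1,q_2$ be smooth on $\M$, with $\A_1=\A_2$ and $q_1=q_2$ on $\mathcal S$, and assume Hypothesis~\ref{hyp}. If $\Lambda_{\A_1,q_1}=\Lambda_{\A_2,q_2}$, then there is $\psi\in C^\infty(\M)$ with $\psi|_\Sigma=0$ such that \eqref{gauge} holds on $\D$.
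\end{thm}

In the product case, (i) says that $T_2-T_1$ exceeds the length of the longest geodesic segment in $M$. Every non-trapping manifold is thus covered. Condition (ii) puts no restriction on $(M,g)$. In particular, on any compact Riemannian manifold with boundary, coefficients that vanish for large $t$ are determined on $\D$, up to gauge, once $T$ is large enough.

Our starting point is the theorem of Feizmohammadi, Ilmavirta, Kian and Oksanen \cite[Theorem 1.3]{FIKO}, which concerns the product case. Let $D_g(x)$ be the supremum of the lengths of the geodesics that pass through $x$ and join boundary points. That theorem assumes that
\begin{itemize}
\item the geodesic ray transform on $M$ is injective on functions and solenoidal one-forms;
\item $T>2\sup D_g$ and $\A_1=\A_2$ on $\Sigma$;
\item $\A_1-\A_2$ and $q_1-q_2$ are supported in $\mathcal E=\{D_g(x)<t<T-D_g(x)\}$.
\end{itemize}
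Theorem~\ref{t1} removes the assumption on the ray transform and the product structure. It needs prior knowledge in one time interval instead of two, and it reaches the optimal set $\D$. In two respects it does not contain the result of \cite{FIKO}. We take all coefficients smooth, whereas $\A\in C^1$, $q\in C^0$ and $g\in C^6$ suffice there. Also, when $D_g$ is not constant, the complement of $\mathcal E$ need not contain a slab satisfying (i).

It is suggested in \cite[Section 5.1]{FIKO} that the need for prior knowledge comes only from the method of proof. Our second theorem shows that \eqref{conj} fails, even in the Euclidean disc.

\begin{thm}\label{t2}
Let $M$ be the closed unit disc in $\R^2$, let $\g$ be the Minkowski metric, and let $0<T<2$. There is a complex valued $q\in C^\infty(\M)$ that vanishes near $\Sigma$, is not identically zero on $\D$, and satisfies $\Lambda_{0,q}=\Lambda_{0,0}$.
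\end{thm}

This is not a gauge effect, since \eqref{gauge} with $\A_1=\A_2$ forces $q_1=q_2$. Theorem~\ref{t2} follows by a conformal transformation from the next proposition, which is proved in Section~\ref{sec5}. We write $\Box=\pd_t^2-\pd_{x^1}^2-\pd_{x^2}^2$, and $\mathcal G_q$ for the forward solution operator of $\Box+q$ on $\R^{1+2}$.

\begin{prop}\label{half}
For every $\delta>0$ there is $q\in C_c^\infty(\R^{1+2};\mathbb C)$, supported in $\{|x^2|<\delta\}$ and with $q(0)\ne0$, that has the following property. If $Z=\{|t|+|x^1|<2,\ x^2<-\delta\}$ and $f\in C_c^\infty(Z)$, then $\mathcal G_qf=\mathcal G_0f$ in $Z$.
\end{prop}

\subsection{Previous literature}
Coefficients that are independent of time, or analytic in time, can be found by the Boundary Control method \cite{Bel,Esk}. That method depends on the unique continuation theorem of Tataru \cite{Tat}, which fails for general smooth time dependence \cite{Al}. Three other approaches are available in the smooth case.

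The first uses high frequency solutions to obtain light ray transforms of the coefficients. It goes back to Stefanov \cite{St}, and the reduction holds on Lorentzian manifolds \cite{SY}. The transform has been inverted on products \cite{KO,FIKO} and on stationary spacetimes \cite{FIO} under assumptions on the spatial geometry. To our knowledge, injectivity of the geodesic ray transform on a general non-trapping manifold is open.

The second approach, due to Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2}, combines controllability with unique continuation outside light cones. It recovers a scalar potential for long times, under a curvature bound and a simplicity condition.

The third is the closest to our proof of Theorem~\ref{t1}. It estimates the difference of two progressing waves on their common front, in the tradition of Bukhgeim and Klibanov \cite{BK}. Krishnan, Rakesh and Senapati \cite{KRS1,KRS2} used it for time dependent lower order terms in Minkowski space, with data at the final time. Oksanen, Rakesh and Salo \cite{ORS} used it to compare two metrics, one of them close to Minkowski. Filippas and Oksanen \cite{FO} recover a compactly supported scalar potential from Cauchy data on the entire boundary of a spacetime region, provided that the region is smoothly foliated by light cones. Our estimate \eqref{flux} is a local version of the estimates in these papers.

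What is new in Theorem~\ref{t1} is that the front estimate is needed at only one point. We use the last light cone that meets the support of the difference of the coefficients. This cone has no caustics where it touches the support; a similar use of optimal null geodesics appears in \cite{KLU}. Lateral data suffice because the solutions that are invisible from the boundary form a finite dimensional space, as in Bardos, Lebeau and Rauch \cite{BLR}. This space need not be trivial for time dependent potentials \cite{LLZ}, and Lemma~\ref{local} shows that it does not interfere near the last cone.

The counterexamples of Oksanen and Sarkkinen \cite{OS} for the recovery of a metric rest on a region that signals from the boundary cannot reach. We know of no earlier counterexample for lower order terms inside $\D$. Our construction borrows two general ideas. Layers of increasing frequency that accumulate on a hypersurface are familiar from counterexamples to unique continuation \cite{Al}. Cancelling a slowly varying error by interactions of fast oscillations goes back to Nash \cite{Nash}.

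\subsection{Outline of the paper}
Section~\ref{sec2} fixes the gauge and passes to sources outside $\M$. Section~\ref{sec3} studies the last light cone and the waves that travel along it. Theorem~\ref{t1} is proved in Section~\ref{sec4}. Section~\ref{sec5} contains the proofs of Theorem~\ref{t2} and Proposition~\ref{half}, and can be read independently.

\section{Preliminaries}\label{sec2}

The assumptions of Theorem~\ref{t1} are in force in Sections~\ref{sec2}--\ref{sec4}. We write
\[
X=L_1-L_2=\A\nabla+q,\qquad \A=\A_1-\A_2,\quad q=q_1-q_2 .
\]

\subsection{Choice of gauge}
The boundary determination contained in the next lemma is standard, see \cite{SY}. We include a proof since our coefficients are complex.

\begin{lem}\label{norm}
There is $\psi\in C^\infty(\M)$, vanishing on $\Sigma\cup\mathcal S$, such that after $L_2$ is replaced by $e^\psi L_2e^{-\psi}$, the coefficients $\A,q$ vanish to infinite order on $\Sigma$ and $\A(\pd_t)=0$.
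\end{lem}

\begin{proof}
Let $r(t,x)$ be the $g(t)$-distance to $\pd M$ and let $Z$ be its $g(t)$-gradient. Integrate $\frac12\A(Z)$ along $Z$ from $\Sigma$ and cut off. This gives a gauge function that vanishes on $\Sigma\cup\mathcal S$, after which $\A(Z)=0$ near $\Sigma$. Green's formula and the equality of the DN maps now give
\begin{equation}\label{ident}
\int_\M u_2\,Xu_1\,dV_{\g}=0
\end{equation}
whenever $L_1u_1=0$ with zero initial data, $L_2^tu_2=0$ with zero final data, and both have Dirichlet data in $C_c^\infty(\Sigma)$.

Take the Dirichlet data $\chi e^{i\rho\varphi_0}$ and $\chi e^{-i\rho\varphi_0}$, where $\chi$ has small support and $d\varphi_0$ is timelike on $\Sigma$. The integrand in \eqref{ident} is supported in a short time interval. In this interval geometric optics gives
\[
u_1=e^{i\rho\varphi_+}a_+,\qquad u_2=e^{-i\rho\varphi_-}a_-\qquad\text{modulo } O(\rho^{-\infty}).
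\]
Here $a_\pm$ are classical symbols equal to $\chi$ on $\Sigma$, and $\varphi_\pm$ are the two solutions of the eikonal equation that equal $\varphi_0$ on $\Sigma$. Thus $\varphi_+-\varphi_-=\kappa r$, where $\kappa^2=-4\langle d\varphi_0,d\varphi_0\rangle\neq0$ on $\Sigma$.

Suppose that $\A=r^m\A'$ and $q=r^{m-1}q'$ with $\A',q'$ smooth; this holds for $m=0$. Integrating by parts in $r$, we find that the coefficient of $\rho^{-m}$ in \eqref{ident} is
\[
\int_\Sigma\chi^2\,(i/\kappa)^m\big((m-1)!\,q'-m!\,\kappa^{-1}\A'\nabla\varphi_0\big),
\]
where the first term is absent if $m=0$. Since $\chi$ is arbitrary, the bracket vanishes. The function $\kappa$ is not linear in $d\varphi_0$, because $\dim\Sigma\ge2$. Hence $q'$ and the tangential part of $\A'$ vanish on $\Sigma$, and the normal part vanishes by the choice of gauge. By induction $\A$ and $q$ are flat on $\Sigma$.

Finally apply the gauge function $\frac12\int_{T_1}^t\A(\pd_t)\,ds$. It is flat on $\Sigma$ and zero on $\mathcal S$.
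\end{proof}

From now on we use this gauge. Our goal is to show that $X=0$ on $\D$.

\subsection{Exterior sources}
Embed $M$ in a closed connected manifold $\hat M$ of the same dimension. Extend $g(t)$ to $\hat M$ and to all $t\in\R$, constant for large $|t|$. Extend $\A_2,q_2$ smoothly to $[0,T]\times\hat M$, extend $X$ by zero, and put $L_1=L_2+X$. Let $G_j$ be the forward solution operator of $L_j$ on $[0,T]\times\hat M$, and let
\[
U=(0,T)\times(\hat M\setminus M).
\]

\begin{lem}\label{ext}
If $f\in C_c^\infty(U)$, then $G_1f=G_2f$ in $U$.
\end{lem}

\begin{proof}
Let $u$ solve $L_2u=0$ in $\M$, with zero initial data and the Dirichlet data of $G_1f$. The DN maps are causal and equal, so $u$ and $G_1f$ also have the same Neumann data on $\Sigma$. The function equal to $u$ in $\M$ and to $G_1f$ outside $\M$ is then a forward solution of $L_2v=f$. Hence it is $G_2f$.
\end{proof}

\subsection{Invisible solutions}
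Let $\mathcal N$ be the space of finite energy solutions of $L_2v=0$ on $[0,T]\times\hat M$ that vanish in $U\cap\mathcal \{T_1<t<T_2\}$. The next lemma is the only place where Hypothesis~\ref{hyp} is used.

\begin{lem}\label{fin}
The space $\mathcal N$ is finite dimensional and consists of smooth functions.
\end{lem}

\begin{proof}
In case (i), every null geodesic of $\R\times\hat M$ meets $U\cap\{T_1<t<T_2\}$. By propagation of singularities \cite[Theorem 26.1.1]{Ho}, every $v\in\mathcal N$ is smooth. The Cauchy data of such $v$ at a fixed time form a closed subspace of $H^1\times L^2$ contained in $H^2\times H^1$. By the closed graph theorem and Rellich's theorem, this subspace is finite dimensional.

In case (ii) we use the following form of Tataru's theorem \cite{Tat}, see also \cite{LL}. If a finite energy solution of a wave equation with smooth time independent coefficients vanishes on $(-\theta,\theta)\times\omega$, with $\omega$ open, then it vanishes where $\dist(x,\omega)<\theta-|t|$. As $v$ vanishes outside $\M$ during the slab, we may take the coefficients to be time independent there as well. It follows that $v=0$ near $t=(T_1+T_2)/2$. So $\mathcal N=0$.
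\end{proof}

\subsection{Causality}
The relations $\le$, $\ll$ and the sets $J^\pm$, $I^\pm$ refer to the globally hyperbolic spacetime $\R\times\hat M$. We use the following facts \cite[Chapters 10 and 14]{ON}. The relation $\le$ is closed and $\ll$ is open. If $p\le p'\le p''$ and one of the two relations is $\ll$, then $p\ll p''$. A causal curve from $p$ to $p'\notin I^+(p)$ is, up to parametrization, an unbroken null geodesic, and none of its interior points is conjugate to an end point.

For $y\in\hat M$ define
\[
\phi_y(p)=\max\{s\in\R:(s,y)\le p\}.
\]
Then $\{\phi_y\ge s\}=J^+(s,y)$ and $\{\phi_y>s\}=I^+(s,y)$. Hence $\phi_y(p)$ is continuous in $(y,p)$, and it is non-decreasing along future directed causal curves.

\section{Progressing waves on the last light cone}\label{sec3}

In this section all equations are considered for $0\le t<T_2$. In this range $X$ is supported in the compact set
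\[
F=\supp X\cap\{t\le T_1\}.
\]
We assume that
\begin{equation}\label{contra}
F\cap I^+(U)\neq\emptyset .
\end{equation}
This will lead to a contradiction in Section~\ref{sec4}.

\subsection{The last cone}

\begin{lem}\label{cone}
There are points $z=(s_0,y_0)\in U$ and $p_0\in F$, and a null geodesic segment $\sigma$ from $z$ to $p_0$, with the following properties. The segment $\sigma$ is the only causal curve from $z$ to $p_0$, no point of $\sigma$ is conjugate to $z$, and $F\cap J^+(z)\subset\sigma$.
\end{lem}

\begin{proof}
By \eqref{contra} there is $y\in\hat M\setminus M$ with $s:=\max_F\phi_y>0$. Then $z^-=(s,y)$ lies in $U$, and $J^+(z^-)$ meets $F$ while $I^+(z^-)$ does not. So there is a null geodesic $\gamma$ from $z^-$ to a point of $F$. Let $z\in U$ be a point of $\gamma$ slightly later than $z^-$.

Take any causal curve from $z$ to a point $p\in F$, and precede it by the part of $\gamma$ from $z^-$ to $z$. Since $p\notin I^+(z^-)$, the result is an unbroken null geodesic. Thus the curve is a continuation of $\gamma$. Let $p_0$ be the latest point of $F\cap J^+(z)$ and let $\sigma$ be the segment from $z$ to $p_0$. No point $p'$ of $\sigma$ lies in $I^+(z^-)$, so the interior point $z$ of the geodesic from $z^-$ to $p'$ is not conjugate to $p'$.
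\end{proof}

In particular $J^+(z)\cap J^-(p_0)=\sigma$. Also $\phi_{y_0}=s_0$ on $\sigma$, and $\phi_{y_0}\le s_0$ on $F$.

\begin{lem}\label{smooth}
Let $\epsilon>0$ be small. There is a neighbourhood $O$ of $\sigma\cap\{t\ge s_0+\epsilon\}$ such that, for all $y$ near $y_0$, the function $\phi_y$ is smooth on $O$ and $\nabla\phi_y$ is past directed and null there. If $\gamma$ is a null geodesic from $(s_0,y)$ to $p$ that is close enough to $\sigma$, then $\phi_y(p)=s_0$, and $\gamma\cap\{t\ge s_0+\epsilon\}$ is an integral curve of $\nabla\phi_y$.
\end{lem}

\begin{proof}
Consider the map $\Phi_y(s,v)=\exp_{(s,y)}v$, where $v$ is future directed and null. Let $p'=\exp_zv'$ be a point of $\sigma\setminus\{z\}$. There are no conjugate points, so by the Gauss lemma the $v$-derivatives of $\Phi_{y_0}$ at $(s_0,v')$ span $\dot\sigma^\perp$. The product of the $s$-derivative with $\dot\sigma$ is a non-zero multiple of $\langle\pd_t,v'\rangle\ne0$. Hence $\Phi_y$ has a smooth local inverse near $p'$, for $y$ near $y_0$.

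For $(y,p)$ near $(y_0,p')$ there is a null geodesic from $(\phi_y(p),y)$ to $p$. As $(y,p)\to(y_0,p')$, every such geodesic converges to the segment of $\sigma$ from $z$ to $p'$, because that segment is the only causal curve between its end points. Therefore $\phi_y$ is the $s$-component of the local inverse. Its level sets are pieces of light cones, so its gradient is null and tangent to their generators. The lemma follows by compactness.
\end{proof}

\subsection{Localization}
The following lemma converts the lateral data into information at a later time.

\begin{lem}\label{local}
There is a neighbourhood $V\subset U$ of $z$ such that, for every distribution $f$ with compact support in $V$, we have $G_1f=G_2f$ outside $J^-(F)$.
\end{lem}

\begin{proof}
Let $V_k\subset U$ be compact neighbourhoods decreasing to $z$. Put
\[
K_k=F\cap J^+(V_k),\qquad Z_k=J^+(V_k)\cup J^-(K_k).
\]
By Lemma~\ref{cone}, the sets $Z_k$ decrease to $Z=J^+(z)\cup J^-(p_0)$. Let $\mathcal N_k$ consist of those $v\in\mathcal N$ whose restriction to $t<T_2$ is supported in $Z_k$. These spaces decrease, and by Lemma~\ref{fin} they are eventually constant. So for large $k$ every $v\in\mathcal N_k$ is supported in $Z$.

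We claim that such a $v$ is zero. A point of $\pd J^+(z)\setminus\sigma$ lies outside the closed set $J^-(p_0)$. It is therefore a limit of points outside $Z$, and $v$ is flat there. The set $\pd J^+(z)$ is the graph of a continuous function on $\hat M$. As $n\ge2$, the curve $\sigma$ is nowhere dense in it, so $v$ is flat on all of $\pd J^+(z)$. Hence $1_{J^+(z)}v$ is a smooth solution that vanishes near $t=0$, and so it vanishes identically. Then $v$ is supported in $J^-(p_0)\subset\{t\le T_1\}$, and thus $v=0$.

Fix such a $k$ and let $V$ be the interior of $V_k$. By density we may assume that $f$ is smooth. The function $w=G_1f-G_2f$ is supported in $J^+(V_k)$ and satisfies $L_2w=-XG_1f$. The right-hand side is supported in $K_k$. Let $w'$ be the solution of the same equation that vanishes for $T_1<t<T_2$; it is supported in $J^-(K_k)$. By Lemma~\ref{ext}, $w-w'$ is the restriction of an element of $\mathcal N_k=0$. Hence $w=w'$.
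\end{proof}

\subsection{Construction of the waves}
Fix $V$ as above, and fix $\epsilon>0$ so small that $\sigma\cap\{t\le s_0+2\epsilon\}\subset V$.

\begin{lem}\label{wave}
Let $\gamma$ be a null geodesic from $(s_0,y)$ to $p_1$ that is close enough to $\sigma$, and write $\phi=\phi_y$. There is a neighbourhood $B$ of $p_1$, and for each $s$ near $s_0$ a distribution $f_s$ compactly supported in $V$, such that
\[
G_jf_s=1_{\{\phi\ge s\}}\,v_{j,s}\quad\text{in }B,\qquad j=1,2.
\]
The functions $v_{j,s}$ are bounded in $C^2(B)$ uniformly in $s$. On $\{\phi=s\}$ we have $v_{j,s}=a_j$, where $a_j$ is smooth, has no zeros in $\overline B$, and satisfies
\begin{equation}\label{transport}
\mathcal T_ja_j:=2\langle\nabla\phi,\nabla a_j\rangle+(\Delta\phi-\A_j\nabla\phi)a_j=0 .
\end{equation}
\end{lem}

\begin{proof}
Take a thin tube of integral curves of $\nabla\phi$ around $\gamma$, from $t=s_0+\epsilon$ until slightly after $p_1$. In this tube solve
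\[
\mathcal T_ja_{j,0}=0,\qquad \mathcal T_ja_{j,k}=L_ja_{j,k-1},\quad 1\le k\le m.
\]
At $t=s_0+\epsilon$ let $a_{j,k}=0$ for $k\geq1$, and let $a_{j,0}$ be a bump function that is independent of $j$ and non-zero on $\gamma$. Then
\[
u_{j,s}=\sum_{k=0}^m a_{j,k}\frac{(\phi-s)_+^k}{k!}\qquad\text{satisfies}\qquad L_ju_{j,s}=(L_ja_{j,m})\frac{(\phi-s)_+^m}{m!}.
\]
Let $\chi(t)$ rise from $0$ to $1$ inside $(s_0+\epsilon,s_0+2\epsilon)$. During this interval the tube lies in $V$, where $L_1=L_2$. So $f_s=[L_j,\chi]u_{j,s}$ is independent of $j$ and supported in $V$. Until slightly after $p_1$ we have
\[
G_jf_s=\chi u_{j,s}-G_j(\chi L_ju_{j,s}).
\]
For large $m$ the last term is bounded in $C^2$, by energy estimates and Sobolev embedding. It vanishes for $\phi\le s$, since $\{\phi\ge s\}$ contains its own causal future. Take $a_j=a_{j,0}$.
\end{proof}

\section{Proof of the uniqueness theorem}\label{sec4}

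We continue to assume \eqref{contra}.

\subsection{A last point}
For $\eta_0>0$, the function $\theta=\phi_{y_0}+\eta_0t$ is strictly increasing along future directed causal curves. Its maximum over $J^-(F)$ is therefore attained at a point $p_1\in F$. Comparing with $p_0$, and using $\phi_{y_0}\le s_0$ on $F$, we get
\[
t(p_1)\ge t(p_0),\qquad \phi_{y_0}(p_1)\ge s_0-\eta_0T .
\]
By Lemma~\ref{cone}, $p_1\to p_0$ as $\eta_0\to0$. We fix a small $\eta_0$.

Near $p_1$ the function $\theta$ is smooth and has timelike gradient. Let $x'$ be coordinates on $\hat M$ centred at the projection of $p_1$, and put $x^0=\theta-\theta(p_1)-|x'|^2$. Then $(x^0,x')$ are coordinates near $p_1$ in which $dx^0$ is timelike. Near $p_1$,
\[
J^-(F)\subset\Pi:=\{x^0\le-|x'|^2\},
\]
and $\pd\Pi$ is spacelike.

Since $n\ge2$, any non-empty open set of null directions at $p_1$ spans the tangent space. Choose $n+1$ linearly independent ones close to the direction of $\sigma$, and follow the corresponding geodesics back to time $s_0$. We obtain functions $\phi^0,\dots,\phi^n$ to which Lemma~\ref{wave} applies. They satisfy $\phi^k(p_1)=s_0$, and their gradients form a frame near $p_1$.

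\subsection{Removal of the zeroth order terms}
Let $h_j$ solve $L_jh_j=0$ near $p_1$, with Cauchy data $(1,0)$ on $\pd\Pi$. Near $p_1$ these functions have no zeros, and $h_1=h_2$ outside $\Pi$. We have
\[
\tilde L_j:=h_j^{-1}L_jh_j=-\Delta+\B_j\nabla,\qquad \B_j=\A_j-2d\log h_j .
\]
The one-form $\B=\B_1-\B_2$ is supported in $\Pi$. We will show that it vanishes near $p_1$.

\subsection{The estimate on the front}
Let $\phi$ be one of the functions $\phi^k$. With $v_{j,s}$ as in Lemma~\ref{wave}, put
\[
w_s=v_{1,s}/h_1-v_{2,s}/h_2\qquad\text{on }\{\phi\ge s\}.
\]
By Lemma~\ref{local}, $w_s$ vanishes outside $\Pi$. In $\{\phi>s\}$ we have $\tilde L_2w_s=-\B\nabla(v_{1,s}/h_1)$, and hence
\begin{equation}\label{bulk}
|\tilde L_2w_s|\le C|\B| .
\end{equation}
The function $a_j/h_j$ satisfies \eqref{transport} with $\B_j$ in place of $\A_j$, and $\nabla\phi$ is tangent to the level sets of $\phi$. Subtracting the two transport equations gives
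\begin{equation}\label{front}
2\langle\nabla\phi,\nabla w_s\rangle+(\Delta\phi-\B_2\nabla\phi)w_s=(\B\nabla\phi)\,a_1/h_1\qquad\text{on }\{\phi=s\}.
\end{equation}

For small $\eta>0$ let $\Omega=\Pi\cap\{x^0\ge-\eta\}$, a set of diameter $O(\sqrt\eta)$. Norms and surface measures will be Euclidean in the coordinates $(x^0,x')$. Apply the divergence theorem to the energy current of $-\Delta+1$ associated with the timelike field $-\nabla x^0$, over the region
\[
\{\phi\ge s,\ \ \tau\le x^0\le0\},\qquad -\eta\le\tau\le0 .
\]
Since $w_s$ vanishes outside $\Pi$, boundary terms arise only on the slice $x^0=\tau$ and on the null hypersurface $\phi=s$. Both are past boundaries, so the two terms have the same sign. The first is the usual energy. The integrand of the second dominates $|\langle\nabla\phi,\nabla w_s\rangle|^2+|w_s|^2$. Gronwall's inequality in $\tau$ now gives
\begin{equation}\label{flux}
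\int_{\Omega\cap\{\phi=s\}}\big(|\langle\nabla\phi,\nabla w_s\rangle|^2+|w_s|^2\big)\le C\int_{\Omega\cap\{\phi>s\}}|\tilde L_2w_s|^2,
\end{equation}
with $C$ independent of $s$ and $\eta$. Combining \eqref{bulk}, \eqref{front} and \eqref{flux}, we obtain
\[
\int_{\Omega\cap\{\phi=s\}}|\B\nabla\phi|^2\le C\|\B\|^2_{L^2(\Omega)} .
\]
On $\Omega$ the values of $\phi$ lie in an interval of length $O(\sqrt\eta)$. Integrating in $s$ and summing over $\phi^0,\dots,\phi^n$ yields
\[
\|\B\|_{L^2(\Omega)}^2\le C\sqrt\eta\,\|\B\|_{L^2(\Omega)}^2 .
\]
For small $\eta$ this forces $\B=0$ near $p_1$.

\begin{proof}[Proof of Theorem~\ref{t1}]
Under the assumption \eqref{contra}, we have shown that $\A=2d\log(h_1/h_2)$ near $p_1$. Since $\A(\pd_t)=0$, the ratio $h_1/h_2$ is independent of $t$ there. It equals $1$ outside $\Pi$, and $\pd_t$ is transversal to $\pd\Pi$. So $h_1=h_2$ near $p_1$. It follows that $\A=0$ and $qh_1=Xh_1=0$ near $p_1$, which contradicts $p_1\in\supp X$. Hence $X=0$ on $I^+(U)\cap\{t\le T_1\}$.

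Now transpose the operators and reverse time. The identity in Lemma~\ref{ext} transposes to the same identity for the backward solution operators of $L_j^t$. The difference
\[
L_1^t-L_2^t=-\A\nabla+q-\operatorname{div}\A
\]
still has the properties in Lemma~\ref{norm}, and Hypothesis~\ref{hyp} is unaffected. The same argument therefore gives $X=0$ on $I^-(U)\cap\{t\ge T_2\}$.

Since $X=0$ on $\mathcal S$ and $\D\subset I^+(U)\cap I^-(U)$, we conclude that $X=0$ on $\D$. This is \eqref{gauge}, with the function $\psi$ of Lemma~\ref{norm}.
\end{proof}

\section{Construction of invisible potentials}\label{sec5}

\subsection{From the half space to the disc}

\begin{proof}[Proof of Theorem~\ref{t2}, assuming Proposition~\ref{half}]
Translate time so that $|t|\le\tau=T/2<1$ on $\M$. Write $y=(t,x^1,x^2)$, and consider
\[
\mathcal O=\{\langle y,y\rangle>0\},\qquad \iota(y)=y/\langle y,y\rangle .
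\]
The set $\mathcal O$ is the complement of $J^+(0)\cup J^-(0)$, so it is causally convex, and it contains $\overline\Sigma$. The map $\iota$ is a conformal involution of $\mathcal O$. It preserves the time orientation, because $d\iota_y$ is a positive multiple of the reflection in the spacelike vector $y$.

On $\iota(\overline\Sigma)$ we have $x^2\le(1-\tau^2)^{-1}$. Choose constants with
\[
(1-\tau^2)^{-1}<c<c'<(1-\tau)^{-1},
\]
and a neighbourhood $Y\Subset\mathcal O$ of $\overline\Sigma$ with $\iota(Y)\subset\{x^2<c\}$. By Proposition~\ref{half}, after a dilation and a translation, there is $q\in C_c^\infty(\{x^2>c\})$ with $q(0,0,c')\ne0$ such that $\mathcal G_q$ and $\mathcal G_0$ agree for sources and observations in $\iota(Y)$.

Put $\tilde q=\langle y,y\rangle^{-2}q\circ\iota$. Since $|\iota(y)|\to\infty$ at $\pd\mathcal O$, this function extends by zero to a smooth function on $\R^{1+2}$. It vanishes on $Y$, and it does not vanish at the point $(0,0,1/c')\in\D$. The Kelvin transform $\mathcal Ku=\langle y,y\rangle^{-1/2}u\circ\iota$ satisfies
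\[
(\Box+\tilde q)\mathcal Ku=\langle y,y\rangle^{-2}\mathcal K(\Box+q)u\quad\text{on }\mathcal O,
\]
and the same identity holds with $q=\tilde q=0$. Forward solutions on the causally convex set $\mathcal O$ are unique. Hence $\mathcal G_{\tilde q}f=\mathcal G_0f$ in $Y$ for all $f\in C_c^\infty(Y)$.

Let $h\in C_c^\infty(\Sigma)$ and let $u$ be the corresponding solution of $\Box u=0$, continued slightly past $t=\tau$. Let $\chi(x)$ be compactly supported in the open disc, with $\M\cap\supp(1-\chi)\subset Y$. Choose $f\in C_c^\infty(Y)$ equal to $\Box(\chi u)$ for $t\le\tau$. Then $\mathcal G_0f=\chi u$ for $t\le\tau$. The function $w=\mathcal G_{\tilde q}f-\mathcal G_0f$ vanishes near $\Sigma$ and near $t=-\tau$, and $(\Box+\tilde q)w=-\tilde qu$ in $\M$. So $u+w$ solves the equation with potential $\tilde q$ and has the same Cauchy data on $\Sigma$ as $u$. Thus $\Lambda_{0,\tilde q}=\Lambda_{0,0}$.
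\end{proof}

The rest of the section proves Proposition~\ref{half}. We start from a small potential and place infinitely many thin layers in front of it. Each layer oscillates so fast along the tangential directions that its first and second order reflections are negligible. At third order it converts an incoming wave into a wave along one tangential null direction, turns this wave into the other null direction, and converts it back. Any two causally related points of a plane $x^2=\mathrm{const}$ are joined by two such legs. The layer can therefore imitate an arbitrary causal kernel, and we use it to cancel the reflection from the previous layers.

\subsection{Reflection operators}
Put $z_1=(t+x^1)/2$, $z_2=(t-x^1)/2$ and $x=x^2$. Then $t=z_1+z_2$, and
\[
P:=e^{-t}\,\Box\, e^{t}=(1+\pd_{z_1})(1+\pd_{z_2})-\pd_x^2 .
\]
In the dual variables $\zeta=(\xi,\nu)$ the symbol is $P(\zeta)=\lambda^2+\nu^2$, where
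\[
\lambda(\xi)=(1+i\xi_1)^{1/2}(1+i\xi_2)^{1/2}=\mu+i\kappa,\qquad \mu>0 .
\]
We also write $\lambda$ for the Fourier multiplier $\lambda(D_z)$. From $\xi_1+\xi_2=2\mu\kappa$ and $\xi_1\xi_2=1+\kappa^2-\mu^2$, we see that $\xi_1,\xi_2$ are the two numbers $\mu\kappa\pm\sqrt{(\mu^2-1)(1+\kappa^2)}$. Consequently, for $i=1,2$,
\begin{gather}
\mu\ge1,\qquad |\xi_i|\le\mu(2|\kappa|+1),\label{l1}\\
|\kappa|\ge2\mu\quad\Longrightarrow\quad \frac{|\kappa|}{3\mu}\le(\operatorname{sgn}\kappa)\,\xi_i\le2\mu|\kappa| .\label{l2}
\end{gather}
Also $|\lambda|\le1+|\xi|$ and $|P(\zeta)|\ge\mu^2\geq1$. So $G=P^{-1}$ has norm at most $1$ on $L^2(\R^3)$. Its kernel in the variable $x$ is $\Gamma e^{-|x-x'|\lambda}$, where $\Gamma=(2\lambda)^{-1}$. Unmarked operator norms are $L^2$ norms.

Call an operator \emph{causal} if its kernel is supported in $\{z\ge z'\}$, the inequality being componentwise. The operators $\Gamma$ and $e^{-s\lambda}$, $s\ge0$, are causal, since their symbols are bounded and holomorphic for $\operatorname{Im}\xi_1,\operatorname{Im}\xi_2<0$. Hence $G$ is causal too. For a square $Q=(-\ell,\ell)^2$ put $|A|_Q=\|1_QA1_Q\|$. Causal operators satisfy $1_QAB1_Q=(1_QA1_Q)(1_QB1_Q)$, and so
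\begin{equation}\label{mult}
|AB|_Q\le|A|_Q\,|B|_Q .
\end{equation}

For $q\in C_c^\infty(\R^3)$ with $\|q\|_\infty\le\frac12$, let
\[
\TT_q=q(1+Gq)^{-1}=q-qGq+qGqGq-\cdots .
\]
Then $e^{-t}\mathcal G_qe^t=G-G\TT_qG$. For $a\in\R$ define
\[
(E_af)(\cdot,x)=e^{-|x-a|\lambda}f,\qquad E_a'h=\int e^{-|x-a|\lambda}h(\cdot,x)\,dx .
\]
Both operators have norm at most $1$. Between opposite sides of the plane $x=a$ we have $G=E_a\Gamma E_a'$. If $q$ is supported in $\{x>a\}$, its \emph{reflection operator} is the causal operator
\[
R_a(q)=E_a'\TT_qE_a\quad\text{on }L^2(\R^2).
\]
It has norm at most $1$. For sources and observations in $\{x<a\}$,
\begin{equation}\label{refl}
e^{-t}(\mathcal G_q-\mathcal G_0)e^t=-E_a\Gamma R_a(q)\Gamma E_a' .
\end{equation}

\begin{lem}\label{compose}
Let $q$ be supported in $\{x>x_+\}$ and $p$ in $\{x_-<x<x_+\}$, both bounded by $\frac12$. Write $E_\pm=E_{x_\pm}$, $S=e^{-(x_+-x_-)\lambda}$ and $R=R_{x_+}(q)$. Then
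\[
R_{x_-}(q+p)=R_{x_-}(p)+\tau'R(1-\varrho R)^{-1}\tau,
\]
where
\[
\tau=S-\Gamma E_+'\TT_pE_-,\qquad \tau'=S-E_-'\TT_pE_+\Gamma,\qquad \varrho=\Gamma E_+'\TT_pE_+\Gamma .
\]
\end{lem}

\begin{proof}
Let $u+G(q+p)u=E_-f$. For $x>x_+$ this reads $u+Gqu=E_+f'$, where $f'=Sf-\Gamma E_+'(pu)$. Hence $qu=\TT_qE_+f'$, and $E_+'(qu)=Rf'$. In the layer it reads $u+Gpu=E_-f-E_+\Gamma Rf'$, so that
\[
pu=\TT_p(E_-f-E_+\Gamma Rf').
\]
Substituting into the definition of $f'$ gives $f'=\tau f+\varrho Rf'$, and $\|\varrho R\|\le\frac14$. Finally $R_{x_-}(q+p)f=E_-'(pu)+SRf'$.
\end{proof}

\subsection{Parameters and frequency localization}
The layers are indexed by large integers $k$. The constants $C,c>0$ below do not depend on $k$. Put
\[
d=k^{-2},\qquad W_k=(k!)^{35},\qquad N=k^{30}W_k,\qquad \eps=e^{-k^2/3}.
\]
Then $W_{k+1}\ge k^5N$ and $\log N=O(k\log k)$. In particular $\eps N^C\le e^{-3k}$ for any fixed $C$ and all large $k$. We measure the smoothness of reflection operators by
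\[
\|R\|_k=\|\omega_k(D)\,R\,\omega_k(D)\|,\qquad \omega_k(\xi)=\exp\big((|\kappa|/W_k)^{1/6}\big).
\]
Note that $\|R\|\le\|R\|_{k+1}\le\|R\|_k$.

The $k$-th layer lies between the planes $x_+=x_k$ and $x_-=x_{k+1}=x_k-7d$, all of which will lie in $|x|<1$. We use three cutoffs $\rho_0,\rho_1,\rho_2$ in $x$, supported in $x_-+[3d,4d]$, $x_-+[2d,5d]$ and $x_-+[d,6d]$ respectively. We require that $\int\rho_0=1$, that $0\le\rho_1,\rho_2\le1$, and that $\rho_{i+1}=1$ on $\supp\rho_i$. They are rescalings of fixed functions of Gevrey class $2$. Thus the $m$-th derivatives of $d\rho_0,\rho_1,\rho_2$ are bounded by $C(Cm^2/d)^m$.

Fix also a Gevrey $2$ function $\chi(z)$ with $0\le\chi\le1$, equal to $1$ on $[-2,2]^2$ and supported in $(-3,3)^2$. Put $\eta(z,x)=\chi(z)\rho_1(x)$. Repeated integration by parts gives
\begin{gather}
|\hat\eta(\zeta)|\le Ce^{-c(d|\zeta|)^{1/2}},\label{g1}\\
\Big|\int\rho_2(x)e^{-|x-x_\pm|\lambda}e^{i\nu x}\,dx\Big|\le Ce^{-d\mu-c(d|\nu\pm\kappa|)^{1/2}} .\label{g2}
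\end{gather}
The Fourier transform is normalized so that multiplication by $p$ becomes convolution with $\hat p$. We write $\hat A$ for the kernel of an operator $A$ on the Fourier side.

The oscillations will be chosen so that the following even subadditive functions are bounded on their frequencies:
\begin{align*}
\vartheta_0(\xi)&=\Big(\frac{\dist(\xi_1,N^{72}\Z)}{N}\Big)^{1/2}+\Big(\frac{|\xi_1|}{N^{78}}\Big)^{1/2}+\Big(\frac{|\xi_2|}{N^{18}}\Big)^{1/2},\\
\vartheta(\zeta)&=\vartheta_0(\xi)+(|\nu|/N)^{1/2}.
\end{align*}
Let $\Pi$ now denote the Fourier projection onto $\{|\zeta|\le4N^2\}$.

\begin{lem}\label{freq}
Suppose that $\TT=\rho_2\TT\rho_2$ and $|\hat\TT(\zeta,\zeta')|\le\delta_1e^{-\vartheta(\zeta-\zeta')}$. Then, for large $k$ and with $\omega=\omega_{k+1}(D)$,
\begin{itemize}
\item[(a)] $\|\omega E_-'\TT E_+\omega^{-1}\|+\|\omega^{-1}E_+'\TT E_-\omega\|\le\delta_1N^C$;
\item[(b)] $\|E_-'\TT E_-\|_{k+1}\le\delta_1N^C$;
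\item[(c)] $\|E_-'\TT E_-\|\le\|\Pi\TT\Pi\|+\delta_1e^{-N^{1/7}}$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\lambda(\xi')=\mu'+i\kappa'$. Since $Nd\to\infty$, we may bound the right-hand side of \eqref{g2} by $C\exp(-d\mu-2(|\nu\pm\kappa|/N)^{1/2})$. Integrating in $\nu$ and $\nu'$, we find that for signs $s,s'$ the Fourier kernel of $E_s'\TT E_{s'}$ is at most $C\delta_1N^2e^{-\Phi}$, where
\[
\Phi=d\mu+d\mu'+\vartheta_0(\xi-\xi')+\big(|\kappa+ss'\kappa'|/N\big)^{1/2}.
\]

For (a) we have $ss'=-1$. The ratio $\omega_{k+1}(\xi)/\omega_{k+1}(\xi')$ and its inverse are at most $\exp(1+(|\kappa-\kappa'|/N)^{1/2})$, and $\int e^{-\vartheta_0}\le N^C$. Schur's test gives (a).

Now let $s=s'=-$ and put $H=1+\Phi$. We claim that
\begin{equation}\label{claim}
\mathsf k:=|\kappa|+|\kappa'|\le5NH^5/d .
\end{equation}
With $\Theta=\xi-\xi'$, the definition of $\Phi$ gives
\[
\mu,\mu'\le H/d,\qquad |\kappa+\kappa'|\le NH^2,\qquad |\Theta_2|\le N^{18}H^2,\qquad \dist(\Theta_1,N^{72}\Z)\le NH^2 .
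\]
To prove \eqref{claim} we may assume that $\mathsf k>5NH^2$. Then $\kappa$ and $\kappa'$ have opposite signs, and each has modulus at least $2NH^2\ge2H/d$. By \eqref{l2},
\[
\frac{d\,\mathsf k}{3H}\le|\Theta_i|\le\frac{2H\mathsf k}{d},\qquad i=1,2 .
\]
Hence $\mathsf k\le3N^{18}H^3/d$ and $|\Theta_1|\le6N^{18}H^4/d^2$. If $H^2\ge N^{18}$, the first bound gives \eqref{claim}. Otherwise $|\Theta_1|<N^{72}/2$, so $|\Theta_1|=\dist(\Theta_1,N^{72}\Z)\le NH^2$, and $\mathsf k\le3NH^3/d$. This proves \eqref{claim}.

From \eqref{claim} and \eqref{l1} we get
\begin{equation}\label{decay}
H\ge c\big(d^2(|\xi|+|\xi'|)/N\big)^{1/6}.
\end{equation}
Since $N/(dW_{k+1})\le k^{-3}$, \eqref{claim} also gives $\omega_{k+1}(\xi)\omega_{k+1}(\xi')\le e^{H/2}$. Estimating the Hilbert--Schmidt norm by means of \eqref{decay} proves (b).

For (c), let $\pi$ be the Fourier projection onto $\{|\xi|\le N^2\}$ and put $A=E_-'\TT E_-$. By \eqref{decay},
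\[
\|A-\pi A\pi\|\le\delta_1N^Ce^{-c(d^2N)^{1/6}}.
\]
If $|\xi|\le N^2$ and $|\zeta|>4N^2$, then $|\nu\pm\kappa|\ge N^2$. So \eqref{g2} shows that $(1-\Pi)\rho_2E_-\pi$ and $\pi E_-'\rho_2(1-\Pi)$ have norm at most $e^{-N^{1/2}}$. As $\|\TT\|\le\delta_1N^C$ by Schur's test, (c) follows.
\end{proof}

\subsection{The inductive step}
Let $Q_k=(-\ell_k,\ell_k)^2$, where $1<\ell_k\le2$ and $\ell_{k+1}=\ell_k-d$.

\begin{lem}\label{step}
Let $k$ be large. Let $q\in C_c^\infty(\{x>x_k\})$ with $\|q\|_\infty\le\frac12$, and suppose that $R=R_{x_k}(q)$ satisfies
\begin{equation}\label{ind}
\|R\|_k\le1-1/k,\qquad |R|_{Q_k}\le e^{-k^2}.
\end{equation}
Then there is a smooth $p$, supported in $\supp\eta$ and with $\|p\|_{C^m}\le C_m\eps N^{C(m+1)}$ for all $m$, such that $\|p\|_\infty\le\frac12$ and $R_{x_{k+1}}(q+p)$ satisfies \eqref{ind} with $k+1$ in place of $k$.
\end{lem}

\begin{proof}
\emph{Step 1: the kernel to be imitated.} For $x\in\supp\rho_0$ put
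\[
R^x=e^{-(x_+-x)\lambda}Re^{-(x_+-x)\lambda}.
\]
This operator is causal, and $|R^x|_{Q_k}\le e^{-k^2}$ by \eqref{mult}. With $H=1+d\mu+(|\kappa|/W_k)^{1/6}$, \eqref{l1} gives $|\lambda|+|\xi|\le CW_kd^{-2}H^7$. We also have $\|R\|_k\le1$, $x_+-x\ge d$ and $H^{7m}e^{-H}\le(7m)^{7m}$. It follows that the kernel $R^x(z,z')$ is smooth, and that each of its derivatives of order $m$ in $(x,z,z')$ is the kernel of an operator of norm at most $C(CW_kd^{-2}m^7)^m$.

Let $\chi_k$ equal $1$ on $Q_{k+1}$, be supported in $Q_k$, and have $m$-th derivatives bounded by $C(Cm^2/d)^m$. Expand
\[
K(x,z,z')=\rho_0(x)\chi_k(z)\chi_k(z')\,e^{t-t'}R^x(z,z')
\]
in a Fourier series on $(-\pi,\pi)^5$:
\[
K=\sum_{j\in\Z^5}\gamma_j\,e^{i(j_0x+j'\cdot z+j''\cdot z')},\qquad j=(j_0,j',j'').
\]
Each $\gamma_j$ is an average in $x$ of pairings of $R^x$ with bounded functions supported in $Q_k$. Using this directly, and also after $m$ integrations by parts with $m$ optimized, we get
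\[
|\gamma_j|\le Ce^{-k^2},\qquad |\gamma_j|\le C\exp\big(-c(d^2|j|/W_k)^{1/7}\big).
\]
Let $\mathcal J=\{j:|j|_\infty\le N\}$, and let $K_N$ be the partial sum over $\mathcal J$. Since $d^2N/W_k=k^{26}$ and $26/7>3$,
\begin{equation}\label{tail}
\sup|K-K_N|\le e^{-k^3}.
\end{equation}

\emph{Step 2: the layer.} Choose distinct integers $l_j\in[1,N^6]$ for $j\in\mathcal J$, and put $\alpha_j=l_jN^{72}$ and $\beta_j=l_jN^{12}$. Define the amplitudes
\[
a_j=\eps\eta\,e^{ij''\cdot z},\qquad b_j=\eps\eta,\qquad c_j=\eps^{-2}\alpha_j\beta_j\gamma_j\,\eta\,e^{i(j_0x+j'\cdot z)},
\]
and set
\[
p=\sum_{j\in\mathcal J}\Big(a_je^{i\beta_jz_2}+b_je^{i(\alpha_jz_1-\beta_jz_2)}+c_je^{-i\alpha_jz_1}\Big).
\]
We call $(0,\beta_j)$, $(\alpha_j,-\beta_j)$ and $(-\alpha_j,0)$ the carriers of $a_j$, $b_j$ and $c_j$. As $|\gamma_j|\le C\eps^3$, the stated bounds for $p$ hold.

Let $I_i=(1+\pd_{z_i})^{-1}$, which has the kernel $e^{-(z_i-z_i')}1_{\{z_i\ge z_i'\}}$ in the variable $z_i$. We will compare $\TT_p$ with the causal operator
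\[
\TT^0=-\sum_{j\in\mathcal J}\frac1{\alpha_j\beta_j}\big(c_jI_2b_jI_1a_j+a_jI_1b_jI_2c_j\big).
\]
The function $\vartheta$ is at most $2$ on the carriers, and $\vartheta(\zeta)\le4(|\zeta|/N)^{1/2}$ for all $\zeta$. By \eqref{g1} and subadditivity, $\|e^{\vartheta}\hat p\|_{L^1\cap L^\infty}\le\eps N^C$. The same bound holds for each amplitude. The symbols of $G$ and $I_i$ are bounded by $1$, so $|\hat\TT_p(\zeta,\zeta')|$ is at most the sum of the convolution powers of $|\hat p|$ at $\zeta-\zeta'$, and similarly for $\TT^0$. Therefore Lemma~\ref{freq} applies to $\TT_p$, $\TT^0$ and their difference, with $\delta_1=\eps N^C$.

\emph{Step 3: smoothness of the new reflection.} By Lemma~\ref{compose} and parts (a) and (b) of Lemma~\ref{freq},
\[
\|R_{x_-}(q+p)\|_{k+1}\le\eps N^C+(1+\eps N^C)\|R\|_k\le1-\frac1{k+1}.
\]
Here we expanded $(1-\varrho R)^{-1}$ in a Neumann series and used $\|\varrho\|\le\eps N^C$.

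\emph{Step 4: the low frequency part of $\TT_p$.} We claim that
\begin{equation}\label{low}
\|\Pi(\TT_p-\TT^0)\Pi\|\le e^{-k^2}(CN^{-2}+\eps N^C).
\end{equation}
The terms of degree at least four in $p$ have total norm at most $\eps^4N^C$, which is acceptable. In the remaining terms and in $\TT^0$, replace $\eta$ by its Fourier truncation to $|\zeta|\le N^2/2$. By \eqref{g1} this causes an error of at most $N^Ce^{-N^{1/2}}$. All amplitudes now have spectrum in $|\zeta|\le N^2$.

Expand $p-pGp+pGpGp$ into products of amplitudes. If the carriers in a product do not add up to zero, their sum has length at least $N^{12}$, and the product vanishes between the two projections $\Pi$. Inspection of the signs shows that at most three carriers add up to zero only if they are those of $a_j$, $b_j$ and $c_j$, for one and the same $j$. For each $j$ there remain six products, one for each ordering.

In these products each factor $G$ acts at frequencies within $6N^2$ of a partial sum of the carriers. For $|\zeta|\le6N^2$ we have, dropping the index $j$,
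\begin{align*}
P(\zeta\pm(0,\beta,0))^{-1}&=(\pm i\beta)^{-1}(1+i\xi_1)^{-1}\big(1+O(N^{-8})\big),\\
P(\zeta\pm(\alpha,0,0))^{-1}&=(\pm i\alpha)^{-1}(1+i\xi_2)^{-1}\big(1+O(N^{-8})\big),\\
P(\zeta\pm(\alpha,-\beta,0))^{-1}&=O\big((\alpha\beta)^{-1}\big).
\end{align*}
If the factors act in the order $a,b,c$, the partial sums are $(0,\beta)$ and $(\alpha,0)$. If they act in the order $c,b,a$, the partial sums are $(-\alpha,0)$ and $(0,-\beta)$. These two orderings give the two terms of $\TT^0$ with index $j$, up to an error $C|\gamma_j|N^{-8}$. In each of the other four orderings one partial sum is $\pm(\alpha,-\beta)$, so the norm is at most $C|\gamma_j|/\beta\le C|\gamma_j|N^{-12}$. Summing over at most $N^6$ indices proves \eqref{low}.

\emph{Step 5: cancellation.} The operator $\TT^0$ acts at each fixed $x$ as a causal operator $\TT^0(x)$ in $z$. Since $\chi=1$ on $Q_{k+1}$, its kernel on $Q_{k+1}\times Q_{k+1}$ is
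\[
-\rho_1(x)^3e^{-(t-t')}\,1_{\{z\ge z'\}}\big(K_N(x,z,z')+K_N(x,z',z)\big).
\]
Replace $K_N$ by $K$, using \eqref{tail}. Because $K$ is supported in $\{z\ge z'\}$, the second term then vanishes almost everywhere, and the first becomes $-\rho_0(x)R^x(z,z')$. Moreover
\[
\int\rho_0(x)\,e^{-(x-x_-)\lambda}R^xe^{-(x-x_-)\lambda}\,dx=SRS .
\]
By \eqref{mult} we obtain
\[
|E_-'\TT^0E_-+SRS|_{Q_{k+1}}\le Ce^{-k^3}.
\]
The operators $\tau-S$, $\tau'-S$ and $\varrho$ are causal and have norm at most $\eps N^C$. So \eqref{mult} also gives
\[
|\tau'R(1-\varrho R)^{-1}\tau-SRS|_{Q_k}\le\eps N^Ce^{-k^2}.
\]
Combine these two bounds with \eqref{low}, Lemma~\ref{freq}(c) and Lemma~\ref{compose}. The result is
\[
|R_{x_-}(q+p)|_{Q_{k+1}}\le e^{-k^2}(CN^{-2}+\eps N^C)+Ce^{-k^3}+e^{-N^{1/7}}\le e^{-(k+1)^2}
\]
for large $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{half}]
We may assume that $\delta<1$. Choose $k_0$ so large that Lemmas~\ref{freq} and~\ref{step} apply for $k\ge k_0-1$, and that $7\sum_{k\ge k_0-1}k^{-2}<\delta$. Take $\ell_{k_0}=2$, and centre the layer with index $k_0-1$ at $x=0$. Then $\ell_k>1$ and $|x_k|<\delta$ for all $k$.

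Let $q_{k_0}=\delta_0\eta$, where $\eta$ is the cutoff of that layer and $\delta_0>0$. As in Step 2 above, Lemma~\ref{freq}(b) applies to $\TT_{q_{k_0}}$, with $\delta_1$ tending to zero with $\delta_0$. So \eqref{ind} holds at $k=k_0$ if $\delta_0$ is small.

Lemma~\ref{step} now produces $q_{k+1}=q_k+p_k$ for all $k\ge k_0$. The layers are disjoint, so $\|q_k\|_\infty\le\frac12$ throughout. Since $\eps=e^{-k^2/3}$ and $\log N=O(k\log k)$, the sequence $q_k$ converges in $C^\infty$. Its limit $q$ has compact support in $\{|x|<\delta\}$, and $q(0)=\delta_0\neq0$.

Let $Q=(-1,1)^2$, which is the set $\{|t|+|x^1|<2\}$. We have
\[
R_{-\delta}(q_k)=e^{-(x_k+\delta)\lambda}R_{x_k}(q_k)\,e^{-(x_k+\delta)\lambda},
\]
so $|R_{-\delta}(q_k)|_Q\le e^{-k^2}$ by \eqref{mult}. As $\TT_{q_k}\to\TT_q$ in norm, $|R_{-\delta}(q)|_Q=0$. The proposition follows from \eqref{refl} and \eqref{mult}.
\end{proof}

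\subsection{Remarks}
In the proof of Theorem~\ref{t1}, the finite dimensionality of $\mathcal N$ served only to establish Lemma~\ref{local}. Suppose instead that the coefficients agree near $t=T$, and that the Cauchy data of $u$ at $t=T$ are measured together with the DN map, as in \cite{KRS1}. Then $G_1f-G_2f$ has zero Cauchy data at $t=T$, and Lemma~\ref{local} is immediate. With these data the argument gives \eqref{gauge} in the chronological future of $\Sigma$ for every metric $\g=-dt^2+g(t)$. No foliation by light cones, such as the one in \cite{FO}, is needed.

Three questions are left open. The potential in Theorem~\ref{t2} is complex valued and the construction is two dimensional, so we do not settle \eqref{conj} for real potentials or in a fixed dimension $n\ge3$. We do not know whether the slab in Theorem~\ref{t1} can be dispensed with on a non-trapping manifold when $T$ is large. Finally, Lemma~\ref{wave} uses pointwise bounds for the waves, and we have not proved Theorem~\ref{t1} at the low regularity of \cite{FIKO}.

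\end{document}
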